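\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\PV}{\operatorname{PV}}

\begin{document}

\title{Singular sets in optimal design problems\\ with fractional diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We estimate the singular set of the free boundary in the volume constrained design problem for $(-\Delta)^\alpha$ in $\R^n$. Its dimension is at most $n-4$ when $0<\alpha\le 1/2$, and at most $n-7$ when $\alpha$ is close to $1$. The best bound known, even without the constraint, was $n-3$. Both estimates follow from a classification of minimizing cones. In particular, free boundaries of minimizers of the thin one-phase problem have no singularities when $n=3$.
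\end{abstract}

\section{Introduction}

This paper concerns the size of the singular set in a nonlocal optimal design problem. The model asks for the best insulating layer of given volume around a heated body, when heat is exchanged over long distances. The diffusion is governed by
$$
(-\Delta)^\alpha u(x)=c_{n,\alpha}\PV\int_{\R^n}\frac{u(x)-u(x')}{|x-x'|^{n+2\alpha}}\,dx',\qquad 0<\alpha<1 .
$$
Fix a smooth bounded domain $D\subset\R^n$, $n\ge2$, a nonzero function $0\le\varphi\in H^\alpha(D)$, and $\omega>0$. The problem is to minimize
\begin{equation}\label{P}
\frac{c_{n,\alpha}}2\iint\frac{|u(x)-u(x')|^2}{|x-x'|^{n+2\alpha}}\,dx\,dx'
\end{equation}
among all $u\in H^\alpha(\R^n)$ with $u=\varphi$ in $D$ and $|\{u>0\}\setminus D|=\omega$.

The local version goes back to \cite{AAC}; see \cite{MTV} for its singular set. Teixeira and Teymurazyan \cite{TT} introduced \eqref{P}. They obtained existence, $C^{0,\alpha}$ regularity, and $C^{1,\gamma}$ regularity of the free boundary off an $\mathcal H^{n-1}$-null set. For the unconstrained one-phase problem of \cite{CRS}, the singular set has dimension at most $n-3$, by \cite{DS} for $\alpha=1/2$ and by \cite{EKPSS} in general. See also \cite{To} for fractional spectral problems.

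To go further one has to classify minimizing cones in dimensions $n\ge3$. Fern\'andez-Real and Ros-Oton \cite{FR} proved that axially symmetric stable cones are flat for $n\le5$. They conjectured that all stable cones are flat for $n\le6$. As far as we know, without symmetry the question was open for every $n\ge3$ and every $\alpha$, even for minimizers. We prove the following.

\begin{theorem}\label{main}
There is $\alpha_0\in(1/2,1)$ with the following property. Set
$$
\kappa=4\ \text{ if }0<\alpha\le\tfrac12,\qquad \kappa=3\ \text{ if }\tfrac12<\alpha\le\alpha_0,\qquad \kappa=7\ \text{ if }\alpha_0<\alpha<1 .
$$
Problem \eqref{P} has a minimizer, and every minimizer $u$ is locally $C^{0,\alpha}$ in $\R^n\setminus\overline D$. The free boundary $\partial\{u>0\}\setminus\overline D$ is a $C^{1,\gamma}$ hypersurface outside a relatively closed set $\Sigma$. This set is empty if $n<\kappa$, and $\dim_{\mathcal H}\Sigma\le n-\kappa$ otherwise.
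\end{theorem}

\begin{theorem}\label{cones}
Every minimizing cone of the fractional one-phase problem in $\R^n$ is flat if
\begin{enumerate}
\item[(a)] $n=3$ and $0<\alpha\le1/2$, or
\item[(b)] $n\le6$ and $\alpha_0<\alpha<1$.
\end{enumerate}
\end{theorem}

Part (b) is the conjecture of \cite{FR} for minimizers and $\alpha$ near $1$. It matches the sharp bound for $\alpha=1$ (see \cite{DJ}). Its proof uses the classification of classical cones, which for $n=5,6$ is the recent preprint \cite{O}. With \cite{JS} alone it gives $n\le4$ and $\kappa=5$. Part (a) depends on neither.

We do not prove the full conjecture. The number $\alpha_0$ is not explicit, for $1/2<\alpha\le\alpha_0$ we only recover the exponent of \cite{EKPSS}, and we construct no singular cone.

The main difficulty is that the test functions of \cite{JS}, which are built from $D^2u$, are too singular at a thin free boundary. We use $|\nabla u|-c\cdot\nabla u$ instead. It modifies the test function of Sternberg and Zumbrun \cite{SZ} and, for a suitable $c$, vanishes to second order near flat cones. For (a) we combine it with an explicit matrix field, which encodes the equation and the fact that $\nabla u$ is a gradient. For (b) it yields a gap theorem that is uniform as $\alpha\to1$.

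Several ideas come from earlier work. The stability condition was found in \cite{FR} for $C^{2,\gamma}$ cones. Our Step 1 in Section \ref{sec:var} is a continuous version of the comparison with maxima and minima of translates in \cite{SV,CSV}. For nonlocal minimal cones, Tsiamis \cite{Ts} uses similar spherical kernels to prove pinching theorems and flatness in $\R^3$ for small orders. The limiting argument in (b) follows the scheme of \cite{CV}. The treatment of the constraint follows \cite[Chapter 11]{V}.

Section \ref{sec:pre} recalls known results and replaces the constraint by a penalization. Section \ref{sec:var} derives the second variation for cones that are only $C^{1,\gamma}$. Sections \ref{sec:3} and \ref{sec:1} prove the two parts of Theorem \ref{cones}, and Section \ref{sec:rec} returns to \eqref{P}.

\section{Preliminaries}\label{sec:pre}

Let $\beta=1-2\alpha$, $d_\alpha=2^{2\alpha-1}\Gamma(\alpha)/\Gamma(1-\alpha)$, and $d\sigma=d_\alpha y^\beta dx\,dy$ on $\R^{n+1}_+$. We write $U$ for the extension of $u$ from \cite{CS}, so that \eqref{P} equals $\int|\nabla U|^2d\sigma$. For a ball $B$ centered on $\{y=0\}$, with upper half $B^+$ and trace $B'$, and for $\Lambda>0$, put
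$$
I(U,B)=\int_{B^+}|\nabla U|^2d\sigma+\Lambda|\{u>0\}\cap B'| .
$$
A \emph{minimizing cone} is a nonzero $\alpha$-homogeneous $u\ge0$ whose extension minimizes $I$ in every ball. It is \emph{flat} if it is a multiple of $(x\cdot e)_+^\alpha$. Let $n^*(\alpha)\le\infty$ be the first dimension with a nonflat minimizing cone. Throughout, $\Omega=\{u>0\}$.

\begin{theorem}\label{known}
\begin{enumerate}
\item[(i)] {\rm\cite{CRS,EKPSS}} Local minimizers of $I$ are $C^{0,\alpha}$ and nondegenerate, and both phases have positive density. Their blow-up sequences subconverge to minimizers, with Hausdorff convergence of the free boundaries. Flat minimizing cones equal $a(x\cdot e)_+^\alpha$, where $|e|=1$ and $a=a(\alpha,\Lambda)$.
\item[(ii)] {\rm\cite[Corollary 1.2]{DSS}} Let $u\ge0$ be continuous and $\alpha$-harmonic in $\Omega\cap B_1'$. Suppose that
$$u(x)=a((x-x_0)\cdot\nu)_+^\alpha+o(|x-x_0|^\alpha)$$
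at each $x_0\in\partial\Omega\cap B_1'$ having a tangent ball on either side, $\nu$ being the inner normal. If $\{x_n\le-\varepsilon\}\subset\{u=0\}\subset\{x_n\le\varepsilon\}$ in $B_1'$, with $\varepsilon=\varepsilon(n,\alpha)$, then $\partial\Omega$ is $C^{1,\gamma}$ in $B'_{1/2}$.
\item[(iii)] {\rm\cite{EKPSS}} We have $n^*\ge3$, and the singular set of a local minimizer has dimension at most $n-n^*$. A minimizing cone in $\R^{n^*}$ has $C^{1,\gamma}$ free boundary away from the origin.
\item[(iv)] {\rm(\cite{CJK,JS} for $n\le4$, \cite{O} for $n=5,6$)} If $n\le6$, every nonzero one-homogeneous global minimizer $v\ge0$ of $\int|\nabla v|^2+\Lambda|\{v>0\}|$ equals $\sqrt\Lambda(x\cdot e)_+$.
\end{enumerate}
\end{theorem}

Put $G=\R^n\setminus\overline D$.

\begin{lemma}\label{exist}
Problem \eqref{P} has a minimizer. Every minimizer is nonnegative and also minimizes under the constraint $|\{u>0\}\setminus D|\le\omega$.
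\end{lemma}
\begin{proof}
Taking positive parts lowers the energy. Under the relaxed constraint, a nonnegative minimizing sequence is bounded in $H^\alpha$ by the Sobolev inequality. Hence a minimizer $u\ge0$ exists by lower semicontinuity. If its volume were less than $\omega$, all perturbations in small balls of $G$ would be admissible. Then $u$ would be $\alpha$-harmonic, and so positive, in $G$, which has infinite measure. Thus the two problems have the same minimum.
\end{proof}

Let $u$ be a minimizer. If $\chi_\Omega$ is constant on each component of $G$, then $u$ is zero or $\alpha$-harmonic in each of them, and there is no free boundary. We exclude this case.

\begin{lemma}\label{pen}
There is $\Lambda>0$ such that each $x_0\in G$ has a neighborhood in which
\begin{equation}\label{almost}
I(U,B_r)\le I(\widetilde U,B_r)+C\delta^2
\end{equation}
for all balls $B_r$ and all $\widetilde U$ equal to $U$ outside $B_r$. Here $\delta=O(r^n)$ is the change in the volume of the positivity set.
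\end{lemma}
\begin{proof}
The distribution $\nabla\chi_\Omega$ is nonzero in $G$. Its support is not a single point, since $n\ge2$. So there is a smooth horizontal field $Y$ on $\R^{n+1}$, compactly supported away from $\overline D$ and from $x_0$, with $\int_\Omega\Div_xY=1$. Its flow changes the volume by $t+O(t^2)$ and the Dirichlet integral by $-\Lambda t+O(t^2)$. By the Lagrange multiplier rule, $\Lambda$ does not depend on $Y$. Applying the flow to $\widetilde U$ for a time $t=-\delta+O(\delta^2)$ restores the constraint and gives \eqref{almost}.

Suppose $\Lambda\le0$. Center $B_r$ at a density point of $\{u=0\}$ in $G$. Let $\widetilde U$ minimize the Dirichlet integral in $B_r^+$ with the values of $U$ on the curved boundary. Then $\delta\ge0$, so $\int|\nabla(\widetilde U-U)|^2d\sigma\le Cr^{2n}$. The Poisson formula gives $U\ge cy^{2\alpha}$ locally. By the mean value property and Harnack's inequality, $\widetilde U\ge cr^{2\alpha}$ on $B'_{r/2}$. The trace inequality now gives
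$$
cr^{n+4\alpha}\le\int_{B_r'}(\widetilde U-u)^2\le Cr^{2\alpha+2n},
$$
which fails for small $r$.
\end{proof}

\section{A second variation formula}\label{sec:var}

Let $n\ge3$, and let $u$ be a minimizing cone whose free boundary is $C^{1,\gamma}$ away from the origin. Write
$$
S=\mathbb S^{n-1},\qquad V=\nabla u,\qquad w=|V|,\qquad N=V/w\ \text{ in }\Omega .
$$
A prime on a function denotes its value at $x'$. By homogeneity, $w\ge x\cdot V=\alpha u$ on $S$. Rescalings about points of $\partial\Omega\cap S$ converge to minimizers supported in half-spaces, which are multiples of $(x\cdot e)_+^\alpha$. Interior estimates therefore give
\begin{equation}\label{w}
w\asymp\varrho^{\alpha-1}\ \text{ on }\Omega\cap S,\qquad \varrho=\operatorname{dist}(\cdot,\partial\Omega).
\end{equation}
In particular $u\in W^{1,1}_{\rm loc}$. Constants in this section may depend on $u$.

Let $\mathcal K(x,x')=c_{n,\alpha}|x-x'|^{-n-2\alpha}$. For $x,x'\in S$ define
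$$
k=\int_0^\infty r^{n-2+\alpha}\mathcal K(x,rx')\,dr,\qquad
m=\frac12\int_0^\infty\big(1-r^{-\frac{n-2}2}\big)^2r^{n-2+\alpha}\mathcal K(x,rx')\,dr .
$$
Then
\begin{equation}\label{km}
k\asymp c_{n,\alpha}|x-x'|^{1-n-2\alpha},\qquad 0<m\le C|x-x'|^2k,
\end{equation}
with constants that depend only on $n$ when $\alpha\ge3/4$. Finally, on $\Omega\cap S$ set
$$
H(x)=\int_Sk\,(w'-N\cdot V')\,dx',\qquad \E=\int_SwH=\frac12\iint_{S\times S}k\,ww'|N-N'|^2 .
$$
If $N$ is constant, then $u$ is a monotone function of one variable. Hence $\E>0$ unless $u$ is flat.

\begin{proposition}\label{stab}
We have $\E<\infty$ and $\int_SHV=0$. For every $c\in\R^n$,
$$
\E\le\iint_{S\times S}m\,FF',\qquad\text{where }F=w-c\cdot V .
$$
\end{proposition}

\begin{proof}
Let $v-u\in H^\alpha$ be bounded with compact support. Cutting off its extension at large distances, we get
$$
\mathcal I(v):=\frac12\iint\mathcal K\big[(v-v')^2-(u-u')^2\big]+\Lambda\int\big(\chi_{\{v>0\}}-\chi_\Omega\big)\ge0 .
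$$
For $Y\in C_c^\infty(\R^n\setminus\{0\};\R^n)$ let $u_{\varepsilon Y}=u\circ(\mathrm{id}+\varepsilon Y)^{-1}$. Split $\mathcal K$ into a compactly supported part and a smooth integrable part, and change variables. This shows that $\mathcal I(u_{\varepsilon Y})$ is smooth in $\varepsilon$. Its first derivative at $0$ vanishes.

We also record a consequence of \eqref{w}. The measure $d\nu=w\,dx$ on $S$ satisfies $\nu(B_r(x))\asymp r^{n-1}(r+\varrho(x))^{\alpha-1}$ for $x\in\overline\Omega\cap S$ and $r\le2$. Summing over dyadic annuli, we get for such $x$ and $\varepsilon\le1$
\begin{equation}\label{dyadic}
\int_S\min\Big\{1,\frac{|x-x'|^2}{\varepsilon^2}\Big\}k\,d\nu(x')\le C\varepsilon^{1-n-2\alpha}\nu(B_\varepsilon(x)).
\end{equation}
In particular $\iint m\,ww'<\infty$.

\emph{Step 1: $\E$ is finite.} Fix $0\le\eta\in C_c^\infty(\R^n\setminus\{0\})$. Give $\zeta\in S$ the uniform probability, with mean $\mathbb E$. For each $x$, let $s\mapsto v_s(x)$, $0<s<1$, be the increasing rearrangement of $\zeta\mapsto u_{\varepsilon\eta\zeta}(x)$. Equimeasurability and the Hardy--Littlewood inequality give
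$$
0\le\int_0^1\mathcal I(v_s)\,ds=\mathbb E\,\mathcal I(u_{\varepsilon\eta\zeta})-\iint\mathcal K\,G_\varepsilon,
$$
where
$$
G_\varepsilon=\int_0^1v_sv_s'\,ds-\mathbb E\,u_{\varepsilon\eta\zeta}u'_{\varepsilon\eta\zeta}\ge0 .
$$
Thus $\iint\mathcal KG_\varepsilon\le C\varepsilon^2$. In $\Omega$ we have $u_{\varepsilon\eta\zeta}=u-\varepsilon\eta\,\zeta\cdot V+O(\varepsilon^2)$, and $\zeta\cdot V$ is distributed like $w\zeta_1$. So $\varepsilon^{-2}G_\varepsilon\to\frac1n\eta\eta'(ww'-V\cdot V')$ on $\Omega\times\Omega$. By Fatou's lemma,
$$
\iint\mathcal K\eta\eta'\,ww'|N-N'|^2<\infty,
$$
and hence $\E<\infty$.

\emph{Step 2: smooth fields.} For a field $Y$ put $F=Y\cdot V$ and
\begin{equation}\label{B}
\begin{split}
\mathcal B(Y)&=F\,(Y\cdot V'-F')+F'\,(Y'\cdot V-F)\\
&=\big((Y-Y')\cdot V\big)\big((Y-Y')\cdot V'\big)-(Y\wedge Y')\cdot(V\wedge V').
\end{split}
\end{equation}
We claim that $\iint\mathcal K\,\mathcal B(Y)\ge0$ for $Y\in C_c^\infty(\R^n\setminus\{0\};\R^n)$.

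Let $\mathcal K_\delta$ be $\mathcal K$ smoothly cut off at scale $\delta$ near the diagonal. Let $\mathcal I_\delta$ and $\langle\cdot,\cdot\rangle_\delta$ be the corresponding functional and Dirichlet form. Put $Y_1=\frac12(Y\Div Y-DY\,Y)$. Then $\Div Y_1$ is the coefficient of $\varepsilon^2$ in $\det(\mathrm{Id}+\varepsilon DY)$. If $u$ is replaced by a mollification, then
$$
u_{\varepsilon Y}=u-\varepsilon F+\varepsilon^2u_2+o(\varepsilon^2),\qquad 2u_2+2Y_1\cdot V=\Div(FY).
$$
Subtract the first variation of $\mathcal I_\delta$ along $Y_1$ from the coefficient of $\varepsilon^2$ in $\mathcal I_\delta(u_{\varepsilon Y})$. The volume terms cancel, and what remains is
$$
\langle F,F\rangle_\delta-\langle V,FY\rangle_\delta=\frac12\iint\mathcal K_\delta\,\mathcal B(Y).
$$
Since $u\in W^{1,1}_{\rm loc}$, we may remove the mollification from the resulting identity. Now let $\delta\to0$. The variations of $\mathcal I_\delta$ converge to those of $\mathcal I$, by dominated convergence after the change of variables. The right side converges by Step 1, \eqref{w} and the second line of \eqref{B}. The claim follows from minimality.

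\emph{Step 3: reduction to the sphere.} Let $Y$ be smooth and $0$-homogeneous, and let $\eta=\eta(|x|)$ have compact support in $\R^n\setminus\{0\}$. Then
$$
\mathcal B(\eta Y)=(\eta-\eta')^2FF'+\eta^2F(Y\cdot V'-F')+\eta'^2F'(Y'\cdot V-F).
$$
Integrate in polar coordinates over pairs making an angle larger than $\delta$, and let $\delta\to0$. This gives
$$
0\le\iint\mathcal K(\eta-\eta')^2FF'+\int_0^\infty\eta^2r^{n-3}dr\iint_{S\times S}k\,\mathcal B(Y).
$$
Take $\eta=r^{-(n-2)/2}\chi(\varepsilon\log r)$ with $\chi\in C_c^\infty(\R)$. Divide by $2\int\eta^2r^{n-3}dr$ and let $\varepsilon\to0$. We obtain
\begin{equation}\label{Q}
\mathcal Q(Y):=\frac12\iint_{S\times S}k\,\mathcal B(Y)+\iint_{S\times S}m\,FF'\ge0 .
\end{equation}

\emph{Step 4: rough fields.} Let $Y$ be bounded and continuous on $\Omega\cap S$, with $[Y]^2:=\iint k|Y-Y'|^2d\nu\,d\nu'<\infty$. Take a smooth partition of unity $\chi_i$ on $\overline\Omega\cap S$, subordinate to boundedly overlapping balls $B_\varepsilon(x_i)$ with $x_i\in\overline\Omega$. Let $Y_i$ be the $\nu$-averages of $Y$ on these balls, and put $Y_\varepsilon=\sum\chi_iY_i$. Set
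$$
O(x)^2=\frac1{\nu(B_\varepsilon(x))}\int_{B_{4\varepsilon}(x)}|Y'-Y(x)|^2d\nu(x').
$$
For $x,x'\in\Omega\cap S$ with $|x-x'|<\varepsilon$ we have
$$|Y-Y_\varepsilon|(x)\le CO(x),\qquad |Y_\varepsilon-Y_\varepsilon'|\le CO(x)|x-x'|/\varepsilon .$$
Treat the pairs with $|x-x'|<\varepsilon$ and $|x-x'|\ge\varepsilon$ separately, and use \eqref{dyadic}. The result is
$$
[Y-Y_\varepsilon]^2\le C\iint_{|x-x'|<4\varepsilon}k|Y-Y'|^2d\nu\,d\nu'\longrightarrow0 .
$$
Also $Y_\varepsilon\to Y$ boundedly and pointwise, and $[N]<\infty$. By the second line of \eqref{B}, $\mathcal Q(Y_\varepsilon)\to\mathcal Q(Y)$. So \eqref{Q} holds for every smooth function $Y$ of $N$.

\emph{Step 5.} For $s\in\R$, a direct computation gives
$$
\mathcal Q\big(N+s(c-(c\cdot N)N)\big)=\mathcal Q(N)+s\int_SH\,c\cdot V .
$$
This is nonnegative for all $s$, so $\int HV=0$. For $Y=N-c$ we have $F=w-c\cdot V$ and $\frac12\iint k\,\mathcal B(Y)=-\int FH=-\E$. Now apply \eqref{Q}.
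\end{proof}

\section{Cones in three dimensions}\label{sec:3}

Here $n=3$, $0<\alpha\le1/2$, and $u$ is as in Section \ref{sec:var}. For $x,x'\in S$ write
$$
z=x\cdot x'=\cos\vartheta=1-2t,\qquad T=t^{-\alpha},\qquad \ell=\frac{T-1}\alpha,\qquad\lambda=t\ell,\qquad\mu=\alpha\lambda=t(T-1).
$$
Since $\ell$ increases with $\alpha$, we have $\lambda\le2(\sqrt t-t)$. Also $t\le T^{-2}$. Hence
\begin{equation}\label{range}
T\ge1,\qquad0\le\lambda\le\frac12,\qquad0\le\mu\le\frac{T-1}{T^2}\le\min\Big\{\frac14,\frac{4T}{27}\Big\}.
\end{equation}
Let $k_1=\int_0^\infty r^{2+\alpha}\mathcal K(x,rx')\,dr$.

\begin{lemma}\label{kernels}
After multiplying $k,k_1,m$ by a common positive constant,
$$
k=\frac Tt,\qquad k_1=k+\frac{2T}\alpha,\qquad m<\overline m:=\frac{1+\ell}4 .
$$
\end{lemma}
\begin{proof}
Put $v=r^{1/2}-r^{-1/2}$, so that $|x-rx'|^2=r(v^2+4t)$, and symmetrize under $r\mapsto1/r$. Up to a common constant, $k$, $k_1$ and $m$ become the integrals of $1$, $1+v^2$ and $1-(1+v^2/4)^{-1/2}$ against $(v^2+4t)^{-3/2-\alpha}dv$ on $\R$. The mean of $v^2$ for this weight is $2t/\alpha$, which gives the first two formulas.

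Since $1-(1+v^2/4)^{-1/2}\le v^2/8$, the function $T/(4\alpha)-m$ decreases in $t$. Thus $m\le\ell/4+m|_{t=1}$. The substitution $v=2\tan\phi$ gives
$$
m|_{t=1}=1-\frac{\int_0^{\pi/2}\cos^{2+2\alpha}\phi\,d\phi}{\int_0^{\pi/2}\cos^{1+2\alpha}\phi\,d\phi}\le1-\frac\pi4<\frac14,
$$
because the quotient increases with $\alpha$.
\end{proof}

We use this normalization for the rest of the section. It does not affect Proposition \ref{stab}.

Fix $x\in\Omega\cap S$ and use polar coordinates $(\vartheta,\phi)$ for $x'$, with pole $x$. Let $\Pi$ be the plane of $x$ and $x'$. Let $\mathsf J$ be the rotation of $\Pi$ by a right angle which sends $x'$ to $e_\vartheta$. Given functions $p(t)$ and $\psi(t)$, put
$$
A=zp+2t(1-t)p_t+\alpha\psi,\qquad B=zp-\psi,\qquad C=p\sin\vartheta+\psi\cot\vartheta .
$$
Let $Z[p,\psi](x')$ be the matrix equal to $A$ on $\Pi^\perp$ and to $B+C\mathsf J$ on $\Pi$. We take
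\begin{equation}\label{choice}
Z=Z[p,\psi],\qquad p=\frac12+\frac\ell4+\frac43(T-1),\qquad\psi=(1-t)\Big(T+\frac23\mu\Big).
\end{equation}

\begin{lemma}\label{null}
If $e\in\R^3$ and $x\cdot e\ge0$, then $\PV\int_SZe\cdot V'\,dx'\le0$. The principal value is taken by removing caps centered at $x$.
\end{lemma}
\begin{proof}
Write $Z=\frac14Z_0+Z_1$, where
$$
Z_0=Z\Big[\frac{2(1+\alpha)}\alpha T,\ 4(1-t)T\Big],\qquad Z_1=Z[p_1,\psi_1],
$$
$$
p_1=p-\frac{1+\alpha}{2\alpha}T,\qquad\psi_1=\frac23(1-t)\mu .
$$

For $Z_0$ one finds $A=B=zk_1-k$ and $C=k_1\sin\vartheta$. With $q=k_1x'-kx$, this means that
$$
Z_0e\cdot V'=(q\wedge V')\cdot(x\wedge e)+(x\cdot e)\,q\cdot V' .
$$
The functions $(x'-x)\wedge\nabla u(x')$ and $(x'-x)\cdot\nabla u(x')=\alpha u(x')-x\cdot\nabla u(x')$ of $x'\in\R^3$ are smooth and $\alpha$-harmonic near $x$. They vanish at $x$. Write their equations at $x$ in polar coordinates. This gives $\PV\int q\wedge V'=0$ and $\PV\int q\cdot V'=0$, so $Z_0$ contributes nothing.

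Next, $Z_1=O(\vartheta^{-2\alpha})$ and $V'=\nabla_Su'+\alpha u'x'$. Put $Q=\psi_1/\sin\vartheta$. For $e\perp x$, measure $\phi$ from $e$ and take $|e|=1$. Then
$$
Z_1x=p_1x'+Qe_\vartheta,\qquad Z_1e=\cos\phi\,(p_1e_\vartheta-Qx')-A\sin\phi\,e_\phi,
$$
where $A=\partial_\vartheta(p_1\sin\vartheta)+\alpha\psi_1$. By this formula for $A$, the tangential part of $Z_1e$ has divergence $\alpha\,Z_1e\cdot x'$. The tangential part of $Z_1x$ has divergence $\frac12\partial_t\psi_1$.

We integrate by parts. There is no boundary term at $x$, because $\psi_1\to0$, $p_1\sin\vartheta$ is bounded, and $\cos\phi$ has mean zero. For general $e$ we get
$$
\int_SZ_1e\cdot V'=-\frac{x\cdot e}2\int_S(\partial_t\psi_1-2\alpha p_1)\,u' .
$$
Finally, by \eqref{range},
$$
\partial_t\psi_1-2\alpha p_1=\frac76(1-2\alpha)(T-1)+1-\frac23\big[(2-\alpha)\mu+\alpha(1-t)\big]\ge\frac13 .\qedhere
$$
\end{proof}

\begin{lemma}\label{algebra}
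For $-1<\xi<1$ set
$$
\theta=\frac{2-\xi}{2(1-\xi)^2},\qquad b=\frac{(3-\xi)^2}{4(1-\xi^2)},\qquad R=2\theta(k-1)-\frac14 .
$$
For every $x'\ne\pm x$, every unit vector $e$ and every $v\in\R^3$,
$$
\overline m\,|v|\le Ze\cdot v+\frac R2(|v|-e\cdot v)+\frac b2(|v|+e\cdot v).
$$
\end{lemma}
\begin{proof}
We need $\|Z+\frac{b-R}2\|\le\frac{b+R}2-\overline m$ in operator norm. It is enough to show that $A$ and $B$ lie in $[\overline m-b,\ R-\overline m]$ and that
\begin{equation}\label{goal}
C^2\le(b-\overline m+B)(R-\overline m-B).
\end{equation}

First, $\theta\ge3/8$. Moreover
$$
b=2+\frac{(1-3\xi)^2}{4(1-\xi^2)},\qquad\frac1\theta=1-\frac32\xi+\frac{\xi^2}{2(2-\xi)} .
$$
Therefore $b\ge2$ and
\begin{equation}\label{b}
b-\frac{11}8-\frac6{7\theta}\ge\frac{1-12\xi+102\xi^2}{56}>0 .
\end{equation}

Substituting \eqref{choice} gives
\begin{align*}
\overline m-B&=\tfrac34+\tfrac\lambda2-\tfrac13(T-1)+\big(\tfrac73-\tfrac23t\big)\mu,\\
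4tC^2&=(1-t)\big[T+\lambda+\big(4-\tfrac43t\big)\mu\big]^2,\\
4t(R-\overline m-B)&=(1-t)(8\theta T-2\lambda)+\big(8\theta-\tfrac43\big)\mu+4t\big(\tfrac73-\tfrac23t\big)\mu,\\
A-B&=(1-t)\big[\big(\tfrac12-\tfrac53\alpha\big)T+\tfrac23(1+\alpha)\mu\big].
\end{align*}
Define
$$
h=\frac{4-T+7\mu}3,\qquad\rho=3T-1+\frac53\mu,\qquad\Phi=\frac{(T+\frac12+4\mu)^2}\rho,\qquad s=\frac3{8\theta}\in(0,1].
$$
By \eqref{range} and the first three identities,
\begin{equation}\label{three}
\overline m-B\le h,\qquad4t(R-\overline m-B)\ge\frac{(1-t)\rho}s,\qquad C^2\le s\Phi\,(R-\overline m-B).
\end{equation}

The function $h+s\Phi$ is convex in $(T,\mu)$. It is bounded above as $T\to\infty$, and hence nonincreasing in $T$. So its maximum on the polygon $T\ge1$, $0\le\mu\le\min\{\frac14,\frac{4T}{27}\}$ is attained at a vertex. The values there are
$$
\begin{array}{c|ccc}
(T,\mu)&(1,0)&(1,\frac4{27})&(\frac{27}{16},\frac14)\\[2pt]\hline
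h&1&109/81&65/48\\
\Phi&9/8&12769/6552&7803/3440
\end{array}
$$
At each vertex $h\le11/8$ and $\Phi\le16/7$. Thus $h+s\Phi\le\frac{11}8+\frac6{7\theta}<b$ by \eqref{b}. Together with \eqref{three}, this proves \eqref{goal} and the bounds on $B$.

The fourth identity and $\mu\le\alpha/2$ give $-T/3\le A-B\le(1-t)T/2$. Hence $\overline m-A\le h+T/3\le23/12<b$. Also
$$
4t(A-B)\le2(1-t)T\le(1-t)\rho\le4t(R-\overline m-B).
$$
These are the bounds on $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cones}(a)]
Let $u$ be a nonflat minimizing cone in $\R^3$. By Theorem \ref{known}(iii), Section \ref{sec:var} applies. Put
$$
L=\int_Sw,\qquad c=\frac1L\int_SV,\qquad\xi(x)=c\cdot N(x).
$$
Since $N$ is not constant, $|c|<1$.

Fix $x\in\Omega\cap S$. Apply Lemma \ref{algebra} with $\xi=\xi(x)$, $e=N(x)$ and $v=V'$, and integrate in $x'$. Lemma \ref{null} applies because $x\cdot N(x)=\alpha u/w>0$. Since $\int(w'\pm N\cdot V')\,dx'=L(1\pm\xi)$, we obtain
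$$
\int_S\overline m\,w'\,dx'\le\theta H-\Big(\theta+\frac18\Big)L(1-\xi)+\frac b2L(1+\xi)=\theta H .
$$
Let $F=w-c\cdot V=(1-\xi)w$. Use $2(1-\xi)(1-\xi')\le(1-\xi)^2+(1-\xi')^2$, then $m<\overline m$, and then $\int HV=0$:
$$
\iint m\,FF'\le\int_Sw(1-\xi)^2\int_Sm\,w'<\int_S\Big(1-\frac\xi2\Big)wH=\E .
$$
This contradicts Proposition \ref{stab}.
\end{proof}

\section{Cones for $\alpha$ close to one}\label{sec:1}

Suppose that Theorem \ref{cones}(b) fails. Then there are $\alpha_j\to1$, $\alpha_j\ge3/4$, with $n^*(\alpha_j)=n$ for a fixed $3\le n\le6$. Let $u_j$ be nonflat minimizing cones in $\R^n$, to which Section \ref{sec:var} applies. Normalize $\|u_j\|_{L^2(S)}=1$, letting $\Lambda$ depend on $j$. We drop the index $j$ and pass to subsequences freely. Constants are now independent of $j$.

Let $S_+$ be the upper unit hemisphere of $\R^{n+1}$, with the measure $d\sigma=d_\alpha y^\beta d\mathcal H^n$. Let $\|\cdot\|$ be the norm of $L^2(S_+,\sigma)$ and $\nabla_S$ the tangential gradient. Note that $c_{n,\alpha}\asymp d_\alpha\sim2(1-\alpha)$, so that $d_\alpha y^\beta dy\rightharpoonup\delta_0$ locally.

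Let $\Phi$ be bounded with $\|U\nabla_S\Phi\|<\infty$. Testing the equation for $U$ with $U\Phi^2$ gives
\begin{equation}\label{ground}
\|\nabla_S(U\Phi)\|^2=\alpha(n-\alpha)\|U\Phi\|^2+\|U\nabla_S\Phi\|^2 .
\end{equation}
The minimum of $\|\nabla_S\phi\|^2-\alpha(n-\alpha)\|\phi\|^2$ among functions $\phi$ with trace $f$ is
$$
\mathcal A(f)=\sum_la_l\|f_l\|^2_{L^2(S)},\qquad a_l=4^\alpha\frac{\Gamma(\frac{l+\alpha}2)\Gamma(\frac{l+n+\alpha}2)}{\Gamma(\frac{l-\alpha}2)\Gamma(\frac{l+n-\alpha}2)} .
$$
Here $f_l$ are the spherical harmonic components of $f$, and $a_l$ are the usual multipliers of $(-\Delta)^\alpha$ on $\alpha$-homogeneous functions. We have $a_l\ge c\,l^{3/2}-C$ and $a_l\to(l-1)(l+n-1)$. So if $\|f\|_{L^2}$ and $\mathcal A(f)$ are bounded above, then $f$ subconverges in $H^{1/2}(S)$ to some $f_\infty\in H^1(S)$, and
\begin{equation}\label{lsc}
\int_S|\nabla f_\infty|^2-(n-1)f_\infty^2\le\liminf\mathcal A(f).
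\end{equation}

\begin{lemma}\label{limit}
After a rotation, $u\to u_\infty=a(x_n)_+$ in $H^{1/2}(S)$ for some $a>0$. Moreover $\|\nabla U-\nabla u_\infty\|\to0$, and $\Omega\cap S\cap\{x_n<0\}$ has measure tending to zero.
\end{lemma}
\begin{proof}
Since $\mathcal A(u)=0$, there is a limit $u_\infty\ne0$. We extend it to be one-homogeneous in $x$ and independent of $y$. The Poisson kernels are approximate identities uniformly in $j$, and $\sigma$ concentrates on $\{y=0\}$. Hence $\int|U-u_\infty|^2d\sigma\to0$ on bounded sets. The energies are locally bounded by \eqref{ground}.

Let $\chi$ be a cutoff function equal to $1$ on $B_r$ and supported in $B_{r+\delta}$. The competitor $(1-\chi)U$ shows that $\Lambda$ is bounded, so $\Lambda\to\Lambda_\infty$. Let $v\in H^1_{\rm loc}(\R^n)$ equal $u_\infty$ outside $B_r'$. The competitor $\chi v+(1-\chi)U$ gives, by convexity,
$$
\int\chi|\nabla U|^2d\sigma+\Lambda|\Omega\cap B_r'|\le\int_{\R^n}\chi|\nabla v|^2dx+\Lambda|\{v>0\}\cap B_r'|+C\delta+o(1).
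$$
Both terms on the left are lower semicontinuous. So $u_\infty$ minimizes $\int|\nabla v|^2+\Lambda_\infty|\{v>0\}|$. It is not harmonic, hence $\Lambda_\infty>0$, and Theorem \ref{known}(iv) identifies it. Taking $v=u_\infty$ and letting $\delta\to0$ shows that both terms converge. By homogeneity, this gives the remaining assertions.
\end{proof}

For $f$ on $S$, let $\widetilde f(X)=\int_SP(X,x)f(x)\,dx$, $X\in S_+$, be the extension of the $(\alpha-1)$-homogeneous function equal to $f$ on $S$. Then $P\asymp y^{2\alpha}|X-x|^{1-n-2\alpha}$, and the same holds for the kernel in degree $\alpha$. Put
$$
W=\widetilde w,\qquad\mathbf V=\widetilde V=\nabla_xU,\qquad h=\mathbf V/W .
$$
We have $|h|\le1$, and $U\le CW$ because $\alpha u\le w$.

\begin{lemma}\label{bulk}
Let $0<\delta\le1$, $|e|=1$, $g=1-e\cdot h$, and $f\ge0$. Then
\begin{enumerate}
\item[(i)] $\|W\nabla_Sh\|^2\le\E$;
\item[(ii)] $\int_{\{y<\delta\}}(W^2-|\mathbf V|^2)\,d\sigma\le C\delta^2\E$;
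\item[(iii)] $\int_{\{y>\delta\}}\widetilde f^{\,2}d\sigma\le C_\delta(1-\alpha)\|\widetilde f\|^2$;
\item[(iv)] $\E\le C\|Wg\|^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $w_M=\min\{w,Mu\}$. By \eqref{w} and Proposition \ref{stab}, $w_M$ and $w_MN$ lie in $H^\alpha(S)$. Let $W_M$ and $\mathbf V_M$ be their extensions. Test their equations with $|\mathbf V_M|^2/W_M$ and $\mathbf V_M$, respectively, and subtract. This gives
$$
\|W_M\nabla_S(\mathbf V_M/W_M)\|^2=\frac12\iint k\,w_Mw_M'|N-N'|^2\le\E .
$$
Let $M\to\infty$ and use Fatou's lemma.

(ii) We have $W^2-|\mathbf V|^2=\frac12\iint PP'ww'|N-N'|^2$. Also $\min\{P,P'\}\le Cy^{2\alpha}|x-x'|^{1-n-2\alpha}$ and $\int_{\{y<\delta\}}y^{2\alpha}P\,d\sigma\le Cd_\alpha\delta^2$. Now use \eqref{km}.

(iii) On $\{y>\delta\}$ we have $\widetilde f\le C_\delta\int_Sf\le C_\delta\|\widetilde f\|$, and this set has measure at most $C_\delta(1-\alpha)$.

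(iv) Integrate over a ball whose radius, height and distance to $x$ are comparable to $|x-x'|$. This shows that $\int PP'd\sigma\ge c\,d_\alpha|x-x'|^{3-n-2\alpha}\ge c\,m$. Since $Wg$ is the extension of $w-e\cdot V\ge0$, Proposition \ref{stab} gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cones}(b)]
\emph{Step 1: $\E\to0$.} By (ii), $\|W\|^2\le C(1+\E)$. By Lemma \ref{limit}, $\big\||\mathbf V|-\partial_nU\big\|\to0$. So (iv) with $e=e_n$, (ii) and (iii) give
$$
\E\le C\big\|W-|\mathbf V|\big\|^2+o(1)\le C\delta^2\E+o(1)(1+\E).
$$
Taking $\delta$ small proves the claim.

\emph{Step 2: choice of direction.} Let $c=\int_Su^2N$ and $f=u(N-c)$. By \eqref{ground} and (i), $\mathcal A(f)\le\|U\nabla_Sh\|^2\le C\E$. We claim that $\|f\|^2_{H^{1/2}}\le C\E$.

If not, $f/\|f\|_{H^{1/2}}$ converges to a nonzero $f_\infty\in H^1(S)$ for which the left side of \eqref{lsc} is nonpositive. This limit vanishes on the lower hemisphere and is orthogonal to $(x_n)_+$. That is impossible, since $(x_n)_+$ is the first Dirichlet eigenfunction of the upper hemisphere, with eigenvalue $n-1$.

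Now $1-|c|^2=\|f\|^2_{L^2}\le C\E$. Put $e=c/|c|$. The Sobolev embedding gives $\|u(N-e)\|^2_{L^p(S)}\le C\E$ for some $p>2$. By Step 1 and Lemma \ref{limit}, $(N-e)\chi_\Omega\to0$ in measure. H\"older's inequality then yields
\begin{equation}\label{quartic}
\int_Su^2(1-e\cdot N)^2=\frac14\int_Su^2|N-e|^4=o(\E).
\end{equation}

From now on $g=1-e\cdot h$ and $\Theta=\|Wg\|$. By (iv), $0<\E\le C\Theta^2$. By (i) and \eqref{ground},
$$
\|W\nabla_Sg\|+\|\nabla_S(Ug)\|+\|g\nabla_SU\|\le C\Theta .
$$
The Cauchy--Schwarz inequality along meridians gives
$$
\int_{\{y<\delta\}}(Ug)^2d\sigma\le C\int_Su^2g^2+C\delta^2\|\nabla_S(Ug)\|^2 .
$$
On $\{y>\delta\}$ we use $Ug\le CWg$ and (iii). Since $\delta$ is arbitrary, \eqref{quartic} implies
\begin{equation}\label{Ug}
\|Ug\|=o(\Theta).
\end{equation}

\emph{Step 3: no concentration at the free boundary.} On $\Omega\cap S$ we have $(-\Delta)^\alpha w=-H$. Test the equation for $W$ on $S_+$ with $\phi^2/W$, where $\phi=(U-\eta)_+g$ and $\eta>0$. This gives
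$$
\|\phi\nabla_S\log W\|^2\le4\|\nabla_S\phi\|^2+C\|\phi\|^2+2\int_S\frac{H\phi^2}w\le C\Theta^2,
$$
because $\phi\le Cw$ on $S$. Let $\eta\to0$ and put $\tau=U/W$. It follows that $\|Ug\nabla_S\log\tau\|\le C\Theta$.

Given $\varepsilon>0$, choose a logarithmic cutoff $0\le\chi\le1$ on $(0,\infty)$. We require $\chi=1$ on some interval $(0,\tau_\varepsilon]$, $\tau\chi(\tau)\le\varepsilon$ and $\tau|\chi'(\tau)|\le\varepsilon$. For $\Phi=\chi(\tau)g$,
$$
\|U\nabla_S\Phi\|\le\varepsilon\|W\nabla_Sg\|+\varepsilon\|Ug\nabla_S\log\tau\|\le C\varepsilon\Theta .
$$
By \eqref{ground} and $|\mathbf V|\le|\nabla_SU|+U$, we get $\|\Phi\mathbf V\|\le C\varepsilon\Theta+C\|Ug\|$. Where $\tau>\tau_\varepsilon$, we have $|\mathbf V|\le W\le U/\tau_\varepsilon$. Thus $\|g\mathbf V\|\le C\varepsilon\Theta+C_\varepsilon\|Ug\|$, and \eqref{Ug} gives $\|g\mathbf V\|=o(\Theta)$.

Finally, by (ii) and (iii),
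$$
\Theta^2\le\|g\mathbf V\|^2+4\int_{\{y<\delta\}}(W^2-|\mathbf V|^2)\,d\sigma+\int_{\{y>\delta\}}(Wg)^2d\sigma\le\big(C\delta^2+o(1)\big)\Theta^2 .
$$
For small $\delta$ this is a contradiction.
\end{proof}

\section{Back to the constrained problem}\label{sec:rec}

\begin{proof}[Proof of Theorem \ref{main}]
Existence is Lemma \ref{exist}. Let $u$ be a minimizer and $\Lambda$ as in Lemma \ref{pen}. In small balls the error in \eqref{almost} is at most $\frac\Lambda2|\delta|$. So $U$ minimizes there the Dirichlet integral plus a piecewise linear function of the volume, with slopes $\Lambda/2$ and $3\Lambda/2$. For such functionals, $C^{0,\alpha}$ regularity, nondegeneracy and the density estimates hold by the arguments of \cite{CRS}; see \cite[Section 2]{TT}. In particular $\Omega\cap G$ is open, and $u$ is $\alpha$-harmonic there.

Place a free boundary point at the origin. The rescalings $r^{-\alpha}U(rX)$ minimize $I$ on each fixed ball up to an error $Cr^n$. As in \cite[Corollary 3.4]{CRS} and \cite[Lemma 3.4]{EKPSS}, they subconverge to minimizers of $I$, with Hausdorff convergence of the free boundaries. Comparing $U$ with the homogeneous extension of its values on $\partial B_r$ gives Weiss' formula (see \cite{Al}) with an integrable error:
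\begin{multline*}
\frac d{dr}\Big(r^{-n}I(U,B_r)-\alpha r^{-n-1}\int_{(\partial B_r)^+}U^2d\sigma\Big)\\
\ge r^{-n-2}\int_{(\partial B_r)^+}(X\cdot\nabla U-\alpha U)^2d\sigma-Cr^{n-1}.
\end{multline*}
Hence every blow-up is a minimizing cone.

At a point with a tangent ball, the positivity set of each blow-up contains a half-space or is contained in one. The principal eigenvalue on the sphere is strictly monotone with respect to the domain, so the blow-up is $a(x\cdot\nu)_+^\alpha$. Thus Theorem \ref{known}(ii) applies to $u$. It shows that the free boundary is $C^{1,\gamma}$ near every point with a flat blow-up. Let $\Sigma$ be the set of the remaining points. It is relatively closed, and it is empty if $n<n^*(\alpha)$.

Suppose that $n\ge n^*(\alpha)$ and $\mathcal H^d(\Sigma)>0$ for some $d>n-n^*(\alpha)$. Blow up at a point where $\Sigma$ has positive upper $\mathcal H^d_\infty$-density. By Theorem \ref{known}(ii), limits of singular points are singular. So the limit cone has a singular set of positive $\mathcal H^d$ measure, contrary to Theorem \ref{known}(iii).

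Finally, $n^*(\alpha)\ge\kappa$ by Theorem \ref{cones} and Theorem \ref{known}(iii).
\end{proof}

\begin{thebibliography}{99}
\bibitem{AAC} N. Aguilera, H. W. Alt, L. Caffarelli, An optimization problem with volume constraint, SIAM J. Control Optim. 24 (1986).
\bibitem{Al} M. Allen, Separation of a lower dimensional free boundary in a two-phase problem, Math. Res. Lett. 19 (2012).
\bibitem{CJK} L. Caffarelli, D. Jerison, C. Kenig, Global energy minimizers for free boundary problems and full regularity in three dimensions, Contemp. Math. 350 (2004).
\bibitem{CRS} L. Caffarelli, J.-M. Roquejoffre, Y. Sire, Variational problems with free boundaries for the fractional Laplacian, J. Eur. Math. Soc. 12 (2010).
\bibitem{CS} L. Caffarelli, L. Silvestre, An extension problem related to the fractional Laplacian, Comm. Partial Differential Equations 32 (2007).
\bibitem{CV} L. Caffarelli, E. Valdinoci, Regularity properties of nonlocal minimal surfaces via limiting arguments, Adv. Math. 248 (2013).
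\bibitem{CSV} E. Cinti, J. Serra, E. Valdinoci, Quantitative flatness results and $BV$-estimates for stable nonlocal minimal surfaces, J. Differential Geom. 112 (2019).
\bibitem{DJ} D. De Silva, D. Jerison, A singular energy minimizing free boundary, J. Reine Angew. Math. 635 (2009).
\bibitem{DS} D. De Silva, O. Savin, Regularity of Lipschitz free boundaries for the thin one-phase problem, J. Eur. Math. Soc. 17 (2015).
\bibitem{DSS} D. De Silva, O. Savin, Y. Sire, A one-phase problem for the fractional Laplacian: regularity of flat free boundaries, Bull. Inst. Math. Acad. Sin. 9 (2014); arXiv:1401.6443.
\bibitem{EKPSS} M. Engelstein, A. Kauranen, M. Prats, G. Sakellaris, Y. Sire, Minimizers for the thin one-phase free boundary problem, Comm. Pure Appl. Math. 74 (2021); arXiv:1907.11604.
\bibitem{FR} X. Fern\'andez-Real, X. Ros-Oton, Stable cones in the thin one-phase problem, Amer. J. Math. 146 (2024).
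\bibitem{JS} D. Jerison, O. Savin, Some remarks on stability of cones for the one-phase free boundary problem, Geom. Funct. Anal. 25 (2015).
\bibitem{MTV} D. Mazzoleni, G. Tortone, B. Velichkov, On the dimension of the singular set in optimization problems with measure constraint, arXiv:2310.06591.
\bibitem{O} OpenAI, The critical dimension for one-phase Bernoulli minimizers, preprint, September 2026.
\bibitem{SV} O. Savin, E. Valdinoci, Regularity of nonlocal minimal cones in dimension 2, Calc. Var. Partial Differential Equations 48 (2013).
\bibitem{SZ} P. Sternberg, K. Zumbrun, Connectivity of phase boundaries in strictly convex domains, Arch. Ration. Mech. Anal. 141 (1998).
\bibitem{TT} E. V. Teixeira, R. Teymurazyan, Optimal design problems with fractional diffusions, J. Lond. Math. Soc. 92 (2015); arXiv:1503.02613.
\bibitem{To} G. Tortone, Regularity of shape optimizers for some spectral fractional problems, arXiv:2104.12095.
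\bibitem{Ts} R. Tsiamis, Stable $s$-minimal cones in $\R^3$ are flat for $s$ close to zero, arXiv:2608.21340.
\bibitem{V} B. Velichkov, Regularity of the One-phase Free Boundaries, Lect. Notes Unione Mat. Ital. 28, Springer, 2023.
\end{thebibliography}

\end{document}
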